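\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\newcommand{\tors}{\mathrm{tors}}

\title[Hyperelliptic curves in cyclotomic towers]{The Mordell conjecture for hyperelliptic curves in cyclotomic towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

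\begin{abstract}
Parshin and Zarhin conjectured that a curve of genus $g\ge2$ has only finitely many points over the cyclotomic $\Z_p$-extension of $\Q$. We prove this, for all odd primes $p$, for every hyperelliptic curve over $\Q$ with rational Weierstrass points outside an explicit set of density $1/(3\cdot5\cdots(2g+1))$. The result holds over the maximal real subfield of $\Q(\mu_{N^\infty})$ for every odd $N$. It requires no hypothesis on the rank, the endomorphisms or the $p$-adic heights of the Jacobian. The proof is a descent over the infinite extension, in which the real places control one half of the twists and the places above $2$ control the other half. For primes $p$ satisfying two further conditions we also treat the remaining curves. For such primes $p\ge 11$ we show that the curves outside the exceptional set acquire no new points in the tower.
\end{abstract}

\maketitle
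\tableofcontents

\section{Introduction}\label{sec:intro}

A curve $C$ of genus $g\ge2$ has finitely many points over any number field, by Faltings's theorem~\cite{Fal83}. The first approach to this statement, and still the main tool for listing the points, is $p$-adic. Chabauty~\cite{Cha41} and Coleman~\cite{Col85} treated the case where the Mordell--Weil rank of the Jacobian $J$ is less than $g$, and Kim~\cite{Kim09} proposed a nonabelian method with no restriction on the rank. Its first nontrivial step is the Quadratic Chabauty method of Balakrishnan and Dogra~\cite{BD18}, which Besser, M\"uller and Srinivasan~\cite{BMS} rebuilt from a theory of $p$-adic heights. For recent work on the dimension inequality behind Kim's method in large depth, see Zehavi~\cite{Zeh26}.

All of this concerns a fixed number field. However, the $p$-adic height used over $\Q$ in~\cite{BMS} belongs to an infinite extension, the cyclotomic $\Z_p$-extension $\Q_{\infty,p}$, and the basic finiteness theorems are expected to remain true over that field. Mazur~\cite{Maz72} conjectured that $J(\Q_{\infty,p})$ is finitely generated. Parshin and Zarhin~\cite{ZP89} conjectured that $C(\Q_{\infty,p})$ is finite. By Faltings's theorem, the first conjecture implies the second. At a prime of good ordinary reduction, the first conjecture would follow from the nondegeneracy of the canonical $p$-adic height together with the finiteness of the $p$-primary Tate--Shafarevich group, by work of Schneider~\cite{Sch85}. Neither is known in general.

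The results on the conjecture of Parshin and Zarhin that we know of in the literature all prove that some nonzero quotient of $J$ has a finitely generated group of points over the tower. Kato~\cite{Kat04} and Rohrlich~\cite{Roh84} showed this for quotients of modular Jacobians, at every prime. For a general Jacobian one has to assume something about its arithmetic at the prime in question. For instance, Mazur's control theorem~\cite{Maz72} applies when $J$ has good ordinary reduction at $p$ and finite $p^\infty$-Selmer group.

There are good reasons why the proofs over number fields do not carry over. The Hermite--Minkowski theorem is false over $\Q_{\infty,p}$, so the points of $C$ need not lift to finitely many twists of a given \'etale cover. Siksek and Visser~\cite{SV25} have shown that the theorems of Siegel and Shafarevich are false over $\Q_{\infty,p}$ as well. Over anticyclotomic $\Z_p$-extensions, Heegner points contradict the analogue of the Mordell conjecture itself. The recently announced proofs of Vojta's conjecture (see the discussion in~\cite[\S1]{Mel26}) concern points of bounded degree, whereas here the degrees are unbounded.

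In this paper we prove the conjecture for most members of a family that dominates the moduli space of hyperelliptic curves, without bounding the rank of any quotient of $J$. We call a hyperelliptic curve $C/\Q$ of genus $g\ge2$ \emph{split} if all its Weierstrass points are rational. The $2g+2$ branch points then divide $\PP^1(\R)$ into $2g+2$ open arcs. Every second arc contains no image of a real point of $C$, and we call these $g+1$ arcs the \emph{gaps} of $C$. Two distinct gaps, with endpoints $a_1,a_2$ and $b_1,b_2$, have a cross-ratio
\begin{equation}\label{E:cross}
\lambda=\frac{(b_2-a_1)(b_1-a_2)}{(b_2-a_2)(b_1-a_1)}\in\Q_{>0}\,,
\end{equation}
which is well defined up to inversion. We say that $C$ is \emph{aligned} if all these cross-ratios are $2$-adic units. For an integer $N\ge2$, let $F_N$ be the maximal real subfield of $\Q(\mu_{N^\infty})$. Our main theorem is as follows.

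\begin{thm}\label{T:A}
Let $C/\Q$ be a split hyperelliptic curve of genus $g\ge2$.
\begin{enumerate}
\item[(a)] If $C$ is not aligned, then $C(F_N)$ is finite for every odd $N$. In particular, $C(\Q_{\infty,p})$ is finite for every odd prime $p$.
\item[(b)] If two gaps of $C$ have a cross-ratio $\lambda$ with $|\ord_2\lambda|\ge4$, then $C(F_N)$ is finite for every $N$. In particular, $C$ has finitely many points over the cyclotomic $\Z_p$-extension of every real abelian field, for every prime $p$.
\end{enumerate}
\end{thm}

A more general statement, in which only four of the branch points have to be defined over the tower, is Theorem~\ref{T:general}. Aligned curves are rare. Their density among split curves is $1/(3\cdot5\cdots(2g+1))$, which is $1/15$ in genus $2$ and $1/105$ in genus $3$, and a curve and its quadratic twist by $-1$ are never both aligned. The density of the curves in part~(b) tends to $1$ with the genus. See Proposition~\ref{P:density}. Almost all split curves have an absolutely simple Jacobian with endomorphism ring $\Z$, so that the theorem of Kato and Rohrlich applies to no nonzero quotient of $J$ (see Remark~\ref{R:generic}).

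If we restrict the prime, we can include the aligned curves, and for the other curves we can determine the points exactly. To a split curve we attach in \S\ref{subsec:split} an explicit finite set $S$ of primes.

\begin{thm}\label{T:B}
Let $C/\Q$ be a split hyperelliptic curve of genus $g\ge2$. Let $p$ be an odd prime such that all layers of $\Q_{\infty,p}$ have odd narrow class number; this holds for all odd $p\le509$. Suppose that $\ell^{p-1}\not\equiv1\pmod{p^2}$ for all $\ell\in S$. Then $C(\Q_{\infty,p})$ is finite. If moreover $p\ge11$ and $C$ is not aligned, then
\[
C(\Q_{\infty,p})=C(\Q)\,.
\]
\end{thm}

In the last case, any computation of $C(\Q)$, by linear or Quadratic Chabauty, gives the points over the whole tower; see Example~\ref{Ex:Grant}.

We now explain the proof of Theorem~\ref{T:A}. The field $F_N$ has infinitely many quadratic extensions unramified outside $2N\infty$. But Washington's theorem on class numbers in $\Z_p$-extensions~\cite{Was78}, as extended by Friedman~\cite{Fri82}, implies two partial substitutes for Hermite--Minkowski. Among the quadratic extensions unramified outside a given finite set, only finitely many are totally real, and only finitely many are split above $2$.

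Two gaps of $C$ give an equation
\[
y^2=x(x-1)(x-\lambda)\,h(x)
\]
in which the cubic factor is nonnegative on $C(\R)$. By the first substitute, this factor takes only finitely many values on $C(F_N)$ modulo squares. So each point of $C(F_N)$ gives a point on one of finitely many elliptic curves $dy^2=x(x-1)(x-\lambda)$. The twisting parameters $d$ need not have square roots that are abelian over $\Q$, so Kato's theorem is not available. Instead we perform a $2$-descent on these elliptic curves over the whole tower. One of the two descent maps takes totally positive values, and is again controlled by the first substitute. On its kernel, the other map has bounded image at the places above $2$, provided that $\lambda$ is not a $2$-adic unit. It is therefore controlled by the second substitute.

Several ingredients are borrowed. Passing from a hyperelliptic curve to elliptic quotients of its \'etale covers is the basis of the covering methods of Flynn--Wetherell~\cite{FW01} and Bruin~\cite{Bru03} over number fields. The idea that a Selmer group in a cyclotomic tower is small when the real place and the prime of descent single out different subgroups is due to Greenberg~\cite[\S5]{Gre99}; see also Greenberg--Vatsal~\cite{GV00}. They work with $p$-descent in the $\Z_p$-extension. The link between class groups and fine Selmer groups in a $\Z_p$-extension, at a prime different from $p$, is studied by Kundu and Lei~\cite{KL23}. What we add is the Chevalley--Weil step over the tower, and a local estimate at $2$ that holds for all quadratic twists at once. The latter is needed because the Chevalley--Weil step does not tell us which twists occur.

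We do not prove the conjecture of Parshin and Zarhin in general. Our fields are totally real and abelian, our curves are hyperelliptic, and for aligned curves we only have Theorem~\ref{T:B}. We obtain no new information on the nondegeneracy of $p$-adic heights.

The paper is organized as follows. Section~\ref{sec:squares} contains the two substitutes for Hermite--Minkowski. The local estimate is proved in Section~\ref{sec:local}, and in Section~\ref{sec:MW} we combine these results to get a Mordell--Weil theorem for twisted Legendre curves over $F_N$. We prove Theorem~\ref{T:A} and compute the densities in Section~\ref{sec:curves}. Theorem~\ref{T:B} is proved in Section~\ref{sec:odd}.

\subsection{Notation}
We fix $N\ge2$ and write $F=F_N$. We let $K_n$ be the maximal real subfield of $\Q(\mu_{N^n})$, so that $F=\bigcup_nK_n$. For a number field $K$, the class group and the narrow class group are denoted by $\Cl(K)$ and $\Cl^+(K)$. If $S$ is a set of prime numbers, then ``outside $S$'' means at all finite places not above $S$. We write $a\sim b$ if $a/b$ is a nonzero square in the field under consideration. On algebraic extensions of $\Q_2$, the valuation $\ord_2$ is normalized by $\ord_2(2)=1$. A curve given by an affine equation is always understood to be the smooth projective model.

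\section{Square classes in cyclotomic towers}\label{sec:squares}

In this section we bound two groups of square classes in the fields $K_n$. The main result is Proposition~\ref{P:squares}.

\subsection{Class groups}
Let $k$ be an abelian number field and let $p_1,\dots,p_s$ be distinct primes. For $M=p_1^{n_1}\cdots p_s^{n_s}$, let $k_M$ be the extension of $k$ of degree $M$ inside the compositum of the cyclotomic $\Z_{p_i}$-extensions of $k$. We use the following known results.

\begin{thm}\label{T:class}\hfill
\begin{enumerate}
\item[(a)] \textup{(Washington~\cite{Was78} for $s=1$, Friedman~\cite{Fri82})} If all $p_i$ are odd, then $\ord_2\#\Cl(k_M)$ is bounded independently of $M$.
\item[(b)] \textup{(Friedman~\cite{Fri82})} If $p_1=2$, then there are integers $a,b$ such that $\ord_2\#\Cl(k_M)=an_1+b$ whenever all $n_i$ are sufficiently large.
\item[(c)] \textup{(Ferrero--Washington~\cite{FW79}, see also~\cite[Proposition~13.23]{Was97})} The $2$-rank of the class group is bounded in the cyclotomic $\Z_2$-extension of any abelian number field.
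\end{enumerate}
\end{thm}

\begin{cor}\label{C:narrow}
The $2$-rank of $\Cl^+(K_n)$ is bounded independently of $n$.
\end{cor}

\begin{proof}
An elementary abelian $2$-extension of $K_n$ that is unramified at all finite places gives an everywhere unramified extension of $K_n(i)$, whose degree is at least half as large. By class field theory it therefore suffices to bound the $2$-rank of $\Cl(K_n(i))$.

If $N$ is odd, then the fields $K_n(i)$ are of the form $k_M$ with $k=K_1(i)$ and $M$ odd, and we apply Theorem~\ref{T:class}(a).

Let $N=2^eN'$ with $e\ge1$ and $N'$ odd. Put $L_{n,m}=\Q(\mu_{2^{en}N'^m})$, so that $K_n(i)=L_{n,n}$ for $n\ge2$. By Theorem~\ref{T:class}(b), there is an $m\ge2$ such that for all $n\ge m$ the $2$-parts of $\Cl(L_{n,m})$ and $\Cl(L_{n,n})$ have the same order. The degree $[L_{n,n}:L_{n,m}]$ is odd, so the first injects into the second, and they are isomorphic. The fields $L_{n,m}$ lie in the cyclotomic $\Z_2$-extension of $L_{m,m}$, so Theorem~\ref{T:class}(c) finishes the proof.
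\end{proof}

\begin{lemma}\label{L:places}
For every prime $\ell$, the number of places of $K_n$ above $\ell$ is bounded independently of $n$.
\end{lemma}

\begin{proof}
We have $\Gal(\Q(\mu_{N^\infty})/\Q)=\prod_{p\mid N}\Z_p^\times$. The decomposition group at $\ell$ is the preimage of the closed subgroup of $\prod_{p\mid N,\,p\ne\ell}\Z_p^\times$ generated by $\ell$. A power of $\ell$ lies in the open subgroup $\prod(1+2p\Z_p)\cong\prod\Z_p$, and its component in each factor is nontrivial. Since the primes $p$ are distinct, it generates an open subgroup.
\end{proof}

\subsection{Two finite groups of square classes}

\begin{defn}
Let $K$ be a number field and let $S$ be a finite set of primes. We write $K(S)\subset K^\times/K^{\times2}$ for the group of classes with even valuation outside $S$. We let $K(S)^+$ be the subgroup of totally positive classes, and $K(S)^0$ the subgroup of classes that are squares at all places above $2$.
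\end{defn}

The group $K_n(S)$ contains the units modulo squares, so its order is at least $2^{[K_n:\Q]}$. The two subgroups behave very differently.

\begin{prop}\label{P:squares}
For every finite set $S$, the orders of $K_n(S)^+$ and $K_n(S)^0$ are bounded independently of $n$.
\end{prop}

\begin{proof}
By Lemma~\ref{L:places}, the index of $K_n(\emptyset)$ in $K_n(S)$ is bounded. So we may assume that $S=\emptyset$. Write $K=K_n$ and $c=\#\Cl^+(K)[2]$. The number $c$ is bounded by Corollary~\ref{C:narrow}.

If $d\in K(\emptyset)^0$, then $K(\sqrt d)/K$ is unramified at all finite places. Hence $\#K(\emptyset)^0\le c$.

If $d\in K(\emptyset)^+$, then $(d)=\mathfrak a^2$ for a fractional ideal $\mathfrak a$. The map $d\mapsto[\mathfrak a]$ is a homomorphism to $\Cl(K)[2]$, and this group has order at most $c$. The kernel is $U^+/U^2$, where $U$ is the group of units of $K$ and $U^+$ is the group of totally positive units. Since $K$ is totally real, the signature map $U/U^2\to\{\pm1\}^{[K:\Q]}$ is a homomorphism between groups of the same order. So its kernel $U^+/U^2$ has the same order as its cokernel. The cokernel is $\ker(\Cl^+(K)\to\Cl(K))$, which is contained in $\Cl^+(K)[2]$. We conclude that
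\begin{equation}\label{E:cbound}
\#K(\emptyset)^0\le c\qquad\text{and}\qquad\#K(\emptyset)^+\le c^2\,.\qedhere
\end{equation}
\end{proof}

Note that~\eqref{E:cbound} holds for every totally real number field $K$.

\begin{cor}\label{C:finite}
For every finite set $S$, the union of the images of the groups $K_n(S)^+$ in $F^\times/F^{\times2}$ is finite.
\end{cor}

\begin{proof}
It is an increasing union of groups of bounded order.
\end{proof}

\section{Local descent above $2$}\label{sec:local}

Let $L$ be a field of characteristic $0$. For $\lambda\in L\setminus\{0,1\}$ and $d\in L^\times$ we consider the elliptic curve
\[
E=E_{\lambda,d}\colon\ dy^2=q_\lambda(x)\,,\qquad q_\lambda(x)=x(x-1)(x-\lambda)\,.
\]
In terms of $X=dx$ it has a Weierstrass equation with right hand side $X(X-d)(X-d\lambda)$. By~\cite[Proposition~X.1.4]{Sil09} there is an injective homomorphism
\begin{equation}\label{E:kummer}
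(\alpha,\beta)\colon E(L)/2E(L)\hookrightarrow L^\times/L^{\times2}\times L^\times/L^{\times2}\,,
\end{equation}
compatible with field extensions and given by
\[
\alpha(x,y)=dx\quad(x\ne0)\,,\qquad\alpha(0,0)=\lambda\,,\qquad\beta(x,y)=d(x-1)\quad(x\neq1)\,.
\]
If $L$ is a number field and $2$, $d$, $\lambda$ and $\lambda-1$ are units outside $S$, then $\alpha$ and $\beta$ take values in $L(S)$.

\begin{defn}
We write $B(L)\subset E(L)/2E(L)$ for the kernel of $\alpha$.
\end{defn}

For the rest of this section, $L$ is a finite extension of $\Q_2$, with ring of integers $\O$ and residue field $k$. We have
\begin{equation}\label{E:localorder}
\#\bigl(E(L)/2E(L)\bigr)=\#E(L)[2]\cdot\#(\O/2\O)=4\cdot2^{[L:\Q_2]}
\end{equation}
by~\cite[Lemma~I.3.3]{Mil06}. We show that $B(L)$ nevertheless stays small.

\begin{prop}\label{P:local}
Let $d\in L^\times$ be arbitrary.
\begin{enumerate}
\item[(a)] If $L/\Q_2$ is unramified and $\ord_2(\lambda-1)\le0$, then $\#B(L)\le32$. If in addition $\#k\ge16$, then $\#B(L)\le16$.
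\item[(b)] If $|\ord_2\lambda|\ge4$, then $\#B(L)\le8$.
\end{enumerate}
\end{prop}

The substitution $x=\lambda x'$ is an isomorphism from $E_{\lambda,d}$ to $E_{1/\lambda,\,d/\lambda^3}$. It respects $\alpha$, because $(d/\lambda^3)x'=dx/\lambda^4$. So we may assume in both parts that $\lambda\in\O$. The hypothesis of~(a) then says that the reduction $\bar\lambda\in k$ is different from $1$, and that of~(b) says that $\ord_2\lambda\ge4$.

\subsection{The unramified case}
Suppose that $L/\Q_2$ is unramified, and write $[s]$ for the Teichm\"uller lift of $s\in k$. Every $z\in L^\times$ can be written uniquely as $z=2^m[s](1+2t)$ with $m\in\Z$, $s\in k^\times$ and $t\in\O$. We set
\[
\psi(z)=t\bmod 2\,.
\]
Then $\psi\colon L^\times\to k$ is a homomorphism, and so it is trivial on squares. Teichm\"uller lifts are squares. Hence every element of even valuation is a square times an element of $1+2\O$.

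\begin{lemma}\label{L:psi}
For every $a\in\O$ there is a constant $\gamma_a\in k$ such that
\[
\psi([r^2]-a)=\frac{r\sqrt{\bar a}+\gamma_a}{r^2+\bar a}\qquad\text{for all $r\in k$ with $r^2\ne\bar a$}\,.
\]
\end{lemma}

\begin{proof}
Write $\bar a=b^2$ and $a=[\bar a]+2a_1$. Squaring the congruence $[r+b]\equiv[r]+[b]\pmod2$ gives $[r^2+\bar a]\equiv[r^2]+[\bar a]+2[rb]\pmod4$. Therefore
\[
[r^2]-a\equiv[r^2+\bar a]+2\bigl([rb]+[\bar a]+a_1\bigr)\pmod4\,,
\]
and we may take $\gamma_a=\bar a+\bar a_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:local}(a)]
We claim that $\psi(x)$ takes at least $(\#k-4)/4$ values as $(x,y)$ runs through the affine points of $E(L)$ with $x\ne0$.

Suppose first that $\ord_2d$ is odd. For $s\in k^\times$ and $z\in\O$ put $x=[s](1+2z)/2$. Then
\[
q_\lambda(x)=\Bigl(\frac{[s]}2\Bigr)^3(1+2z)\Bigl(1+2z-\frac2{[s]}\Bigr)\Bigl(1+2z-\frac{2\lambda}{[s]}\Bigr)=\Bigl(\frac{[s]}2\Bigr)^3\bigl(1+2G(z)\bigr)\,,
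\]
where $G\in\O[z]$ reduces to $z+(1+\bar\lambda)/s$. By Hensel's lemma, $G$ maps $\O$ onto $\O$. So we can choose $z$ with $q_\lambda(x)\sim d$, and then $x$ is the first coordinate of a point of $E(L)$. Applying $\psi$ to the relation $q_\lambda(x)\sim d$, we find
\[
\psi(x)=\bar z=\psi(d)+\frac{1+\bar\lambda}s\,.
\]
Since $\bar\lambda\ne1$, this takes $\#k-1$ values.

Now suppose that $\ord_2d$ is even. Let $s=r^2\in k\setminus\{0,1,\bar\lambda,\sqrt{\bar\lambda}\}$ and put $x=[s](1+2z)$. Then $q_\lambda([s])$ is a unit, and by Taylor expansion
\[
q_\lambda(x)=q_\lambda([s])\bigl(1+2G(z)\bigr)\,,
\]
where $G\in\O[z]$ reduces to $c_sz$, with
\[
c_s=\frac{s\,\bar q_\lambda'(s)}{\bar q_\lambda(s)}=\frac{s^2+\bar\lambda}{(s+1)(s+\bar\lambda)}\ne0\,.
\]
As before, we can choose $z$ with $q_\lambda(x)\sim d$. Then
\[
\psi(x)=\bar z=c_s^{-1}\bigl(\psi(d)+\psi([s]-1)+\psi([s]-\lambda)\bigr)\,.
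\]
By Lemma~\ref{L:psi}, this equals $A(r)/(r^4+\bar\lambda)$, where
\[
A(r)=\psi(d)(r^2+1)(r^2+\bar\lambda)+(r+\gamma_1)(r^2+\bar\lambda)+\bigl(r\sqrt{\bar\lambda}+\gamma_\lambda\bigr)(r^2+1)\,.
\]
For any $t\in k$, the polynomial $A(r)-t(r^4+\bar\lambda)$ has degree at most $4$. It is nonzero, because the coefficient of $r^3$ is $1+\sqrt{\bar\lambda}\ne0$. So each value $t$ arises from at most four elements $r$. There are at least $\#k-4$ choices for $r$, and the claim follows.

Since $\psi(\alpha(x,y))=\psi(d)+\psi(x)$, the image of $\alpha$ has at least $(\#k-4)/4$ elements. For $\#k\ge16$, equation~\eqref{E:localorder} gives
\[
\#B(L)\le\frac{16\,\#k}{\#k-4}<32\,.
\]
As $\#B(L)$ is a power of $2$, it is at most $16$. For $\#k\le8$, equation~\eqref{E:localorder} alone gives $\#B(L)\le32$.
\end{proof}

\subsection{The case of arbitrary ramification}

\begin{proof}[Proof of Proposition~\ref{P:local}(b)]
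Let $V$ be the image of $1+4\O$ in $L^\times/L^{\times2}$. The square root of $1+4a$ generates the splitting field of $T^2+T-a$, which is unramified over $L$. So $\#V\le2$.

Let $(x,y)\in E(L)$ satisfy $y\ne0$ and $\alpha(x,y)=1$. Then $x\sim d$, and the equation of $E$ gives $x-1\sim x-\lambda$. Hence
\[
\beta(x,y)\sim d(x-1)\sim x(x-\lambda)\,.
\]
If $\ord_2x\ge2$, then $\beta(x,y)\sim-d(1-x)$ lies in $-dV$. If $\ord_2x\le2$, then $\ord_2(\lambda/x)\ge2$, and $\beta(x,y)\sim1-\lambda/x$ lies in $V$. The points of $E(L)[2]$ contribute at most four further values. Since $\beta$ is injective on $B(L)$, we get $\#B(L)\le8$.
\end{proof}

\section{Mordell--Weil groups of twisted Legendre curves}\label{sec:MW}

We now combine the two previous sections.

\begin{defn}\label{D:transverse}
An element $\lambda\in F\setminus\{0,1\}$ is \emph{transverse} if it is totally positive and if, under every embedding $F\to\overline{\Q}_2$, at least one of the following holds:
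\begin{enumerate}
\item[(a)] $N$ is odd and $\ord_2(\lambda-1)\le0$;
\item[(b)] $|\ord_2\lambda|\ge4$.
\end{enumerate}
\end{defn}

\begin{ex}\label{Ex:rational}
Let $\lambda\in\Q_{>0}$. If $\ord_2\lambda\ne0$, then $\lambda$ is transverse for every odd $N$. If $|\ord_2\lambda|\ge4$, then it is transverse for every $N$.
\end{ex}

\begin{thm}\label{T:MW}
Let $\lambda\in F$ be transverse and let $d\in F$ be totally positive. Then $E_{\lambda,d}(F)$ is finitely generated.
\end{thm}

\begin{proof}
Write $E=E_{\lambda,d}$. Choose $n_0$ with $\lambda,d\in K_{n_0}$, and a finite set $S$ such that $2$, $d$, $\lambda$ and $\lambda-1$ are units outside $S$. Let $K=K_n$ with $n\ge n_0$.

At every real place we have $\lambda>0$ and $d>0$. So $q_\lambda(x)<0$ for $x<0$, and all affine real points of $E$ have $x\ge0$. It follows that $\alpha$ maps $E(K)/2E(K)$ into $K(S)^+$.

Next consider the localization map
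\[
B(K)\to\prod_{v\mid2}B(K_v)\,.
\]
By~\eqref{E:kummer}, the map $\beta$ embeds its kernel into $K(S)^0$. If $N$ is odd, then all $K_v/\Q_2$ are unramified. So Proposition~\ref{P:local} applies at every $v\mid2$, and
\[
\#\bigl(E(K)/2E(K)\bigr)\le\#K(S)^+\cdot\#K(S)^0\cdot32^{\#\{v\mid2\}}\,.
\]
By Lemma~\ref{L:places} and Proposition~\ref{P:squares}, the right hand side is bounded independently of $n$. Hence so is the rank of $E(K_n)$.

Choose $m\ge n_0$ such that the rank of $E(K_m)$ is maximal. By a theorem of Ribet~\cite{Rib81}, an abelian variety over a number field $K$ has only finitely many torsion points over $K(\mu_\infty)$. So $E(F)_{\tors}$ is finite, say of order $t$. Every $P\in E(F)$ has a nonzero multiple in $E(K_m)$. Thus $\sigma P-P$ is torsion for all $\sigma\in\Gal(F/K_m)$, and therefore $tP\in E(K_m)$. Multiplication by $t$ on $E(F)$ has finite kernel and finitely generated image, which proves the theorem.
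\end{proof}

\section{Points on hyperelliptic curves}\label{sec:curves}

In this section we prove Theorem~\ref{T:A}. We first treat curves whose equation has a factor of constant sign on the real points.

\subsection{Descent along a totally real double cover}

\begin{defn}\label{D:positive}
Let $K$ be a totally real number field. A \emph{positive factorization} over $K$ is a pair $q,h\in K[x]$ such that
\begin{enumerate}
\item[(i)] $\deg q\in\{3,4\}$, the degree of $h$ is even and positive, and $qh$ is squarefree;
\item[(ii)] under every embedding $K\to\R$, we have $h(x)\ge0$ for all $x\in\R$ with $q(x)<0$.
\end{enumerate}
A finite set $S$ of primes is \emph{adapted} to $(q,h)$ if $2\in S$ and, outside $S$, the coefficients of $q$ and $h$ are integral, while their leading coefficients, their resultant and the discriminant of $q$ are units.
\end{defn}

For such a pair, the curve $y^2=q(x)h(x)$ has genus at least $2$.

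\begin{lemma}\label{L:descent}
Let $(q,h)$ be a positive factorization over $K$ and let $S$ be adapted to it. If $x,y\in K$ satisfy $y^2=q(x)h(x)\ne0$, then $q(x)\in K(S)^+$.
\end{lemma}

\begin{proof}
If $q(x)$ were negative at a real place, then so would be $h(x)$, contrary to~(ii). Let $v$ be a finite place outside $S$. The sum $v(q(x))+v(h(x))$ is even. If $v(x)<0$, then $v(h(x))=v(x)\deg h$ is even. If $v(x)\ge0$, then one of $q(x)$ and $h(x)$ is a unit at $v$, because the resultant is. In both cases $v(q(x))$ is even.
\end{proof}

\begin{thm}\label{T:general}
Let $\lambda\in F$ be transverse, and let $h\in F[x]$ be such that $(q_\lambda,h)$ is a positive factorization over some $K_{n_0}$. Then the curve
\[
C\colon\ y^2=x(x-1)(x-\lambda)\,h(x)
\]
has only finitely many points over $F$.
\end{thm}

\begin{proof}
It suffices to consider affine points $(x,y)$ with $y\ne0$. Choose an adapted set $S$. By Lemma~\ref{L:descent} and Corollary~\ref{C:finite}, there are totally positive $d_1,\dots,d_r\in F$ such that every such point satisfies $q_\lambda(x)=d_jw^2$ for some $j$ and some $w\in F$. In other words, $(x,w)\in E_{\lambda,d_j}(F)$.

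By Theorem~\ref{T:MW}, there is an $m\ge n_0$ such that $E_{\lambda,d_j}(F)=E_{\lambda,d_j}(K_m)$ for all $j$. Hence $x\in K_m$ and $y^2\in K_m$. The group $\Gal(F/K_m)$ is topologically finitely generated, so $F$ contains only finitely many quadratic extensions of $K_m$. Thus all our points are defined over a single number field, and Faltings's theorem~\cite{Fal83} shows that there are finitely many of them.
\end{proof}

\subsection{Curves with rational Weierstrass points}\label{subsec:split}
Let $C/\Q$ be split of genus $g\ge2$. Choose two gaps, with endpoints $a_1,a_2$ and $b_1,b_2$. Let $x$ be the coordinate on $\PP^1$ with $x(a_1)=0$, $x(a_2)=\infty$ and $x(b_1)=1$. Then $x(b_2)$ is the cross-ratio $\lambda$ in~\eqref{E:cross}, and $C$ has an equation
\begin{equation}\label{E:normal}
y^2=q_\lambda(x)h(x)\,,\qquad h\in\Q[x]\,,\quad\deg h=2g-2\,.
\end{equation}
A gap contains no branch point. So the first gap is the negative real axis, we have $\lambda>0$, and the second gap is the open interval between $1$ and $\lambda$. The union of these two gaps is exactly the set where $q_\lambda<0$. Since $q_\lambda h$ is negative on the gaps, $h$ is positive on this set. Hence $(q_\lambda,h)$ is a positive factorization.

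\begin{proof}[Proof of Theorem~\ref{T:A}]
Choose the two gaps so that $\ord_2\lambda\ne0$ in case~(a), and so that $|\ord_2\lambda|\ge4$ in case~(b). By Example~\ref{Ex:rational} and Theorem~\ref{T:general}, the set $C(F_N)$ is finite. For the remaining assertions, note that the cyclotomic $\Z_p$-extension of a real abelian field of conductor $m$ is contained in $F_{mp}$.
\end{proof}

The set $S$ in Theorem~\ref{T:B} is any set adapted to the factorization~\eqref{E:normal}. Here we take two gaps with $\ord_2\lambda\ne0$ if $C$ is not aligned, and any two gaps otherwise.

\subsection{The density of aligned curves}
The gaps of $C$ define a \emph{matching} of the branch points, by which we mean a partition into pairs. The $2$-adic topology defines a second one.

\begin{lemma}\label{L:matching}
Let $\Sigma\subset\PP^1(\Q_2)$ be a finite set of even cardinality. There is exactly one matching of $\Sigma$ for which the cross-ratio~\eqref{E:cross} of any two distinct pairs is a $2$-adic unit.
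\end{lemma}

\begin{proof}
We view $\PP^1(\Q_2)$ as the set of ends of the Bruhat--Tits tree of $\mathrm{PGL}_2(\Q_2)$, which is trivalent. The number $|\ord_2\lambda|$ is the number of edges common to the geodesics from $a_1$ to $a_2$ and from $b_1$ to $b_2$. So we are looking for matchings whose geodesics have no edge in common.

Call an edge \emph{odd} if it has an odd number of elements of $\Sigma$ on each side. Every vertex lies on either no odd edge or exactly two. Hence the odd edges form a disjoint union of geodesics. An edge far enough out towards an end $e$ is odd if and only if $e\in\Sigma$. So these geodesics define a matching of $\Sigma$ with the required property.

Conversely, for any matching, an edge is odd if and only if it lies on an odd number of the geodesics of that matching. If these have no edge in common, then their union is the set of odd edges. This proves uniqueness.
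\end{proof}

Thus $C$ is aligned if and only if its matching by gaps is the matching of Lemma~\ref{L:matching}. To count curves, we fix $c\in\Q^\times$ and consider
\[
y^2=c\prod_{i=1}^{2g+2}(x-e_i)\,,
\]
where the $e_i$ are distinct integers in $[-T,T]$. Densities refer to the limit $T\to\infty$.

\begin{prop}\label{P:density}\hfill
\beg{enumerate}
\item[(a)] A split curve and its quadratic twist by $-1$ are not both aligned.
\item[(b)] The aligned curves have density $1/(3\cdot5\cdots(2g+1))$.
\item[(c)] There is an absolute constant $\theta<1$ such that the curves that do not satisfy the hypothesis of Theorem~\ref{T:A}(b) have density at most $\theta^{\lfloor(g+1)/2\rfloor}$.
\end{enumerate}
\end{prop}

\begin{proof}
The two curves in~(a) have the same branch points and complementary gaps. So their matchings by gaps are different, and~(a) follows from Lemma~\ref{L:matching}.

Put $n=2g+2$ and $e=(e_1,\dots,e_n)$. As $T\to\infty$, the pairs $(e/T,e)$ become equidistributed in $[-1,1]^n\times\Z_2^n$ for the product of the uniform measures. The matching of $\{1,\dots,n\}$ by gaps depends only on the first component, and the $2$-adic matching only on the second. Both are locally constant outside a closed set of measure zero. So in the limit they are independent. The symmetric group preserves the measure and permutes the $3\cdot5\cdots(2g+1)$ matchings transitively. Hence each of the two matchings is uniformly distributed, which gives~(b).

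For~(c), fix the matching by gaps and choose $\lfloor(g+1)/2\rfloor$ disjoint pairs of gaps. For each pair, the condition $|\ord_2\lambda|\ge4$ defines the same nonempty open subset of $\Z_2^4$ in the corresponding four coordinates. Let $1-\theta>0$ be its measure. The conditions for different pairs involve disjoint sets of coordinates, so they are independent.
\end{proof}

\begin{rk}\label{R:generic}
The Jacobian of the generic curve in this family has geometric endomorphism ring $\Z$. By Masser's specialization theorem~\cite{Mas96}, the same holds for a set of curves of density $1$. Such a Jacobian has no quotient of $\GL_2$-type. The elliptic curves used in our proof are quotients of \'etale double covers of $C$, and not of $C$ itself. In particular, the proof does not show that $J(F_N)$ is finitely generated.
\end{rk}

\section{Towers with odd narrow class numbers}\label{sec:odd}

In this section $p$ is an odd prime and $\Q_{n,p}$ is the subfield of $\Q_{\infty,p}$ of degree $p^n$. Under the following condition we can say exactly which twists occur in the proof of Theorem~\ref{T:general}.

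\begin{defn}
Let $S$ be a finite set of primes. We call $p$ \emph{admissible} for $S$ if all $\Q_{n,p}$ have odd narrow class number and $\ell^{p-1}\not\equiv1\pmod{p^2}$ for all $\ell\in S$.
\end{defn}

The second condition means that every $\ell\in S\setminus\{p\}$ is inert in $\Q_{\infty,p}$. The prime $p$ itself is totally ramified.

\begin{lemma}\label{L:509}
If $p\le509$, then all $\Q_{n,p}$ have odd narrow class number.
\end{lemma}

\begin{proof}
Let $K=\Q_{n,p}$ and $L=\Q(\mu_{p^{n+1}})$, and identify $G=\Gal(K/\Q)$ with $\Gal(L/\Q(\mu_p))$. Ichimura and Nakajima~\cite{IN12} proved that $\#\Cl(L)/\#\Cl(\Q(\mu_p))$ is odd for $p\le509$. Since $G$ has odd order, the $2$-part of $\Cl(\Q(\mu_p))$ injects into that of $\Cl(L)$, so the two are equal and $G$ acts trivially on them.

Let $W\subset K^\times/K^{\times2}$ be the group of classes that define extensions unramified at all finite places. Since $L/K$ is totally ramified at $p$, the group $W$ injects $G$-equivariantly into $\mathrm{Hom}(\Cl(L),\F_2)$. So every $w\in W$ is $G$-invariant, and $w\sim\mathrm{N}_{K/\Q}(w)$. The field $\Q(\sqrt{\mathrm{N}_{K/\Q}(w)})$ is then unramified at all finite primes, as $[K:\Q]$ is odd. Hence it equals $\Q$, and $W$ is trivial.
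\end{proof}

\begin{lemma}\label{L:admissible}
Let $p$ be admissible for $S$ and let $K=\Q_{n,p}$. Then $K(\emptyset)^0$ is trivial, and every class in $K(S)^+$ is represented by a positive integer that is a product of distinct primes in $S$.
\end{lemma}

\begin{proof}
By~\eqref{E:cbound}, the groups $K(\emptyset)^0$ and $K(\emptyset)^+$ are trivial. Above each $\ell\in S$ there is a unique place of $K$, and $\ell$ has odd valuation there. So any class in $K(S)^+$ can be moved into $K(\emptyset)^+$ by multiplying it by a product of distinct primes in $S$.
\end{proof}

\begin{thm}\label{T:odd}
Let $(q,h)$ be a positive factorization over $\Q$, let $S$ be adapted to it, and let $p$ be admissible for $S$. Let $C$ be the curve $y^2=q(x)h(x)$.
\begin{enumerate}
\item[(a)] The set $C(\Q_{\infty,p})$ is finite.
\item[(b)] Suppose that $p\ge11$ and that $q=q_\lambda$ with $\lambda>0$ and $\ord_2\lambda\ne0$. Then every point of $C(\Q_{\infty,p})$ that is not a Weierstrass point is rational.
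\end{enumerate}
\end{thm}

\begin{proof}
Let $(x,y)$ be an affine point of $C(\Q_{\infty,p})$ with $y\ne0$. By Lemmas~\ref{L:descent} and~\ref{L:admissible}, we have $q(x)=dw^2$, where $w\in\Q_{\infty,p}$ and $d$ is a product of distinct primes in $S$. So $(x,w)$ lies on one of finitely many curves $D_d\colon dw^2=q(x)$ of genus $1$ over $\Q$. Since all layers of the tower have odd degree, $y$ lies in $\Q(x)$.

\smallskip
(a) The Jacobian of $D_d$ is an elliptic curve over $\Q$, so it is modular~\cite{BCDT01}. By the theorem of Kato and Rohrlich~\cite[Theorem~14.4]{Kat04}, its group of points over $\Q(\mu_{p^\infty})$ is finitely generated. The set $D_d(\Q_{\infty,p})$ is empty or a torsor under a subgroup of this group. It is therefore defined over a finite layer. Hence all our points $(x,y)$ are defined over a single layer, and we apply Faltings's theorem.

\smallskip
(b) Now $D_d$ is the elliptic curve $E=E_{\lambda,d}$, and it suffices to show that $E(K)=E(Q)$ for $K=\Q_{n,p}$ and $n\ge1$. Let $\sigma$ generate $G=\Gal(K/\Q)$. Since $G$ has odd order, the $\F_2[G]$-module $E(K)/2E(K)$ is the direct sum of its invariants and of the submodule
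\[
M=(\sigma-1)\bigl(E(K)/2E(K)\bigr)\,.
\]
Every $G$-equivariant homomorphism from $M$ to a module with trivial action is zero. We use this three times, noting that $\alpha$ and $\beta$ are $G$-equivariant and take values in $K(S)$.

First, $\alpha$ takes values in $K(S)^+$, as in the proof of Theorem~\ref{T:MW}. The action of $G$ on this group is trivial by Lemma~\ref{L:admissible}. So $M\subset B(K)$.

Second, the prime $2$ is inert in $K$. Let $v$ be the place above it. Then $G$ acts on $B(K_v)$, which has order at most $16$ by Proposition~\ref{P:local}(a). The order of $\GL_4(\F_2)$ is $2^6\cdot3^2\cdot5\cdot7$ and $p\ge11$, so this action is trivial. Hence $M$ maps to zero in $B(K_v)$, and $\beta(M)\subset K(S)^0$.

Third, each place above $S$ is fixed by $G$, so the valuation modulo $2$ at such a place vanishes on $\beta(M)$. Thus $\beta(M)\subset K(\emptyset)^0$, which is trivial by Lemma~\ref{L:admissible}.

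By~\eqref{E:kummer} we conclude that $M=0$. So $\sigma$ acts on the lattice $E(K)/E(K)_{\tors}$ by an automorphism of odd order that is the identity modulo $2$. Such an automorphism is the identity, because the kernel of $\GL_r(\Z_2)\to\GL_r(\F_2)$ is a pro-$2$ group.

Chou, Daniels, Krijan and Najman~\cite{CDKN21} proved that $E(\Q_{\infty,p})_{\tors}=E(\Q)_{\tors}$ for every elliptic curve $E/\Q$ and every $p\ge5$. So for $P\in E(K)$, the map $\tau\mapsto\tau P-P$ is a homomorphism from the $p$-group $G$ to $E(\Q)_{\tors}$. It is zero, since $E(\Q)$ has no point of prime order $p\ge11$ by Mazur's theorem~\cite{Maz77}. Hence $P\in E(\Q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
Apply Theorem~\ref{T:odd} to the factorization~\eqref{E:normal}. The Weierstrass points of $C$ are rational by assumption, and the statement about $p\le509$ is Lemma~\ref{L:509}.
\end{proof}

\begin{ex}\label{Ex:Grant}
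Consider the curve of genus $2$
\[
C\colon\ y^2=x(x-1)(x-2)(x-5)(x-6)\,.
\]
Its Jacobian has rank $1$, so its $p^\infty$-Selmer group is infinite for every $p$. Using the method of Chabauty and Coleman, Grant~\cite{Gra94} showed that $C(\Q)$ consists of the six Weierstrass points and the points $(3,\pm6)$ and $(10,\pm120)$.

The gaps are $(-\infty,0)$, $(1,2)$ and $(5,6)$, and the first two have cross-ratio $\lambda=2$. By Theorem~\ref{T:A}, the set $C(F_N)$ is finite for all odd $N$. The set $S=\{2,3,5\}$ is adapted to $q_2$ and $h=(x-5)(x-6)$. For $\ell\in S$ and odd primes $p\le509$, the congruence $\ell^{p-1}\equiv1\pmod{p^2}$ holds only for $(\ell,p)=(3,11)$. So for every prime $p$ with $13\le p\le509$, Theorem~\ref{T:B} shows that $C(\Q_{\infty,p})$ consists of exactly these ten points.
\end{ex}

\begin{thebibliography}{CDKN21}

\bibitem[BD18]{BD18} J.~S. Balakrishnan and N.~Dogra, \emph{Quadratic Chabauty and rational points, I: $p$-adic heights}, Duke Math. J. \textbf{167} (2018), 1981--2038.

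\bibitem[BMS]{BMS} A.~Besser, J.~S. M\"uller and P.~Srinivasan, \emph{$p$-adic adelic metrics and Quadratic Chabauty~I}, arXiv preprint (2021).

\bibitem[BCDT01]{BCDT01} C.~Breuil, B.~Conrad, F.~Diamond and R.~Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. \textbf{14} (2001), 843--939.

\bibitem[Bru03]{Bru03} N.~Bruin, \emph{Chabauty methods using elliptic curves}, J. reine angew. Math. \textbf{562} (2003), 27--49.

\bibitem[Cha41]{Cha41} C.~Chabauty, \emph{Sur les points rationnels des courbes alg\'ebriques de genre sup\'erieur \`a l'unit\'e}, C. R. Acad. Sci. Paris \textbf{212} (1941), 882--885.

\bibitem[CDKN21]{CDKN21} M.~Chou, H.~B. Daniels, I.~Krijan and F.~Najman, \emph{Torsion groups of elliptic curves over the $\Z_p$-extensions of $\Q$}, New York J. Math. \textbf{27} (2021), 99--123.

\bibitem[Col85]{Col85} R.~F. Coleman, \emph{Effective Chabauty}, Duke Math. J. \textbf{52} (1985), 765--770.

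\bibitem[Fal83]{Fal83} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[FeW79]{FW79} B.~Ferrero and L.~C. Washington, \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979), 377--395.

\bibitem[FlW01]{FW01} E.~V. Flynn and J.~L. Wetherell, \emph{Covering collections and a challenge problem of Serre}, Acta Arith. \textbf{98} (2001), 197--205.

\bibitem[Fri82]{Fri82} E.~Friedman, \emph{Ideal class groups in basic $\Z_{p_1}\times\cdots\times\Z_{p_s}$-extensions of abelian number fields}, Invent. Math. \textbf{65} (1982), 425--440.

\bibitem[Gra94]{Gra94} D.~Grant, \emph{A curve for which Coleman's effective Chabauty bound is sharp}, Proc. Amer. Math. Soc. \textbf{122} (1994), 317--319.

\bibitem[Gre99]{Gre99} R.~Greenberg, \emph{Iwasawa theory for elliptic curves}, in: Arithmetic theory of elliptic curves, Lecture Notes in Math. \textbf{1716}, Springer, 1999, 51--144.

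\bibitem[GV00]{GV00} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000), 17--63.

\bibitem[IN12]{IN12} H.~Ichimura and S.~Nakajima, \emph{On the $2$-part of the class numbers of cyclotomic fields of prime power conductors}, J. Math. Soc. Japan \textbf{64} (2012), 317--342.

\bibitem[Kat04]{Kat04} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kim09]{Kim09} M.~Kim, \emph{The unipotent Albanese map and Selmer varieties for curves}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009), 89--133.

\bibitem[KL23]{KL23} D.~Kundu and A.~Lei, \emph{Growth of $p$-parts of ideal class groups and fine Selmer groups in $\Z_q$-extensions with $p\ne q$}, Acta Arith. \textbf{207} (2023).

\bibitem[Mas96]{Mas96} D.~Masser, \emph{Specializations of endomorphism rings of abelian varieties}, Bull. Soc. Math. France \textbf{124} (1996), 457--476.

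\bibitem[Maz72]{Maz72} B.~Mazur, \emph{Rational points of abelian varieties with values in towers of number fields}, Invent. Math. \textbf{18} (1972), 183--266.

\bibitem[Maz77]{Maz77} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES \textbf{47} (1977), 33--186.

\bibitem[Mel26]{Mel26} J.~B. Mello, \emph{On effective integral points in abelian varieties minus several ample divisors}, arXiv:2612.40668.

\bibitem[Mil06]{Mil06} J.~S. Milne, \emph{Arithmetic duality theorems}, 2nd ed., BookSurge, 2006.

\bibitem[Rib81]{Rib81} K.~Ribet, \emph{Torsion points of abelian varieties in cyclotomic extensions}, Enseign. Math. \textbf{27} (1981), 315--319.

\bibitem[Roh84]{Roh84} D.~Rohrlich, \emph{On $L$-functions of elliptic curves and cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

\bibitem[Sch85]{Sch85} P.~Schneider, \emph{$p$-adic height pairings.~II}, Invent. Math. \textbf{79} (1985), 329--374.

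\bibitem[SV25]{SV25} S.~Siksek and R.~Visser, \emph{Curves with few bad primes over cyclotomic $\Z_\ell$-extensions}, Algebra Number Theory \textbf{19} (2025).

\bibitem[Sil09]{Sil09} J.~H. Silverman, \emph{The arithmetic of elliptic curves}, 2nd ed., Grad. Texts in Math. \textbf{106}, Springer, 2009.

\bibitem[Was78]{Was78} L.~C. Washington, \emph{The non-$p$-part of the class number in a cyclotomic $\Z_p$-extension}, Invent. Math. \textbf{49} (1978), 87--97.

\bibitem[Was97]{Was97} L.~C. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Grad. Texts in Math. \textbf{83}, Springer, 1997.

\bibitem[ZP89]{ZP89} Yu.~G. Zarhin and A.~N. Parshin, \emph{Finiteness problems in Diophantine geometry}, Amer. Math. Soc. Transl. (2) \textbf{143} (1989), 35--102.

\bibitem[Zeh26]{Zeh26} S.~Zehavi, \emph{The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory}, arXiv:2611.18218.

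\end{thebibliography}

\end{document}
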